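\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts}
\newcommand{\de}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}_X}
\newcommand{\W}{\mathcal{W}_X}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Fourth order regularity of the volume function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the volume function of a compact K\"ahler manifold has locally semiconvex second derivatives on the big cone, away from a locally finite union of walls. In particular it is four times differentiable almost everywhere. The order four is optimal: on an explicit projective $4$-fold, the volume is five times differentiable at no point of an open cone.
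\end{abstract}

\maketitle

\section{Introduction}
\subsection{The volume function}
On a projective manifold $X^n$, the growth of the linear series $|mD|$ is measured by the volume $\vol(D)=\limsup_m n!\,h^0(X,mD)/m^n$, see \cite[\S 2.2.C]{Laz}. Boucksom \cite{Bo} extended this invariant to a continuous function
$$\vol:H^{1,1}(X,\R)\to\R_{\geq 0}$$
on any compact connected K\"ahler manifold $X^n$. It is positive exactly on the big cone $\B$, and $\vol^{1/n}$ is concave there.

For $X$ projective, $\vol$ is $C^1$ on the big cone by \cite{BFJ,LM,WN}. Answering a question in \cite{FLT}, Cao-Tosatti \cite[Theorem 1.1]{CT} improved this to $C^{1,1}_{\rm loc}$. Their result applies to K\"ahler manifolds that satisfy the transcendental Morse inequality of \cite{BDPP}, which Tosatti \cite{To} has since proved in general. Thus, on every compact K\"ahler manifold,
\begin{equation}\label{diff}
\vol\in C^{1,1}_{\rm loc}(\B),\qquad d\vol_\alpha(\beta)=n\,\Phi(\alpha)\cdot\beta,
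\end{equation}
where $\Phi(\alpha):=\langle\alpha^{n-1}\rangle\in H^{n-1,n-1}(X,\R)$ is the positive product.

We call a function \emph{$k$ times differentiable} at $\alpha$ if its value at $\alpha+\beta$ is a polynomial in $\beta$ up to $o(|\beta|^k)$, as in Alexandrov's theorem on convex functions. Cao-Tosatti showed that $\vol$ is three times differentiable Lebesgue a.e.\ on $\B$, and raised the problem of proving infinite differentiability a.e.\ \cite[Remarks 1.6 and 2.2]{CT}. We show that the correct order is four.

\subsection{Optimal regularity}
The Hessian of $\vol$ is already discontinuous on the blowup of $\mathbb{P}^2$ at a point \cite[Example 2.2.46]{Laz}. It jumps where the exceptional curve enters the non-K\"ahler locus, so any statement of higher order must set such classes aside.

For $\alpha\in\B$, let $S(\alpha)$ be the finite set of prime divisors contained in the non-K\"ahler locus $E_{nK}(\alpha)$. For each prime divisor $D$, the set $\mathcal{C}_D=\{\alpha\in\B: D\notin S(\alpha)\}$ is an open convex cone. We define the \emph{walls} by
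$$\W=\B\cap\bigcup_D\de\mathcal{C}_D.$$
This union is locally finite, so $\W$ is closed in $\B$ and has measure zero. The components of $\B\setminus\W$ are the \emph{chambers}, and $S(\alpha)$ is constant on each of them. One chamber is the whole modified K\"ahler cone $\{S(\alpha)=\emptyset\}$. Recall that $u$ is \emph{semiconvex} if $u+C|\cdot|^2$ is convex for some $C$.

\begin{theorem}\label{t1}
Let $X$ be a compact K\"ahler manifold. Then $\vol$ is $C^2$ on $\B\setminus\W$, and for every $\xi\in H^{1,1}(X,\R)$ the function $\de_\xi^2\vol$ is locally semiconvex there. In particular:
\begin{itemize}
\item[(a)] on $\B\setminus\W$ the third derivatives of $\vol$ are in $L^\infty_{\rm loc}\cap BV_{\rm loc}$;
\item[(b)] $\vol$ is four times differentiable Lebesgue a.e.\ on $\B$.
\end{itemize}
\end{theorem}

One cannot replace four by five, nor make the bound on the fourth derivatives two-sided:

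\begin{theorem}\label{t2}
There are a projective $4$-fold $X$ with $H^{1,1}(X,\R)=N^1(X,\R)$ and a nonempty open cone $\mathcal{U}\subset\B$ such that $\vol$ is not five times differentiable at any point of $\mathcal{U}$, and is not $C^{3,1}$ on any nonempty open subset of $\mathcal{U}$.
\end{theorem}

Theorem \ref{t1} comes from a concavity property of the \emph{inverse} Hessian. For a set $S$ of divisors, let $\langle S\rangle\subset H^{1,1}(X,\R)$ be their span and $S^\perp\subset H^{n-1,n-1}(X,\R)$ its annihilator, which is dual to $H^{1,1}(X,\R)/\langle S\rangle$.

\begin{theorem}\label{t3}
Let $n\geq 2$, and consider a chamber on which $S(\alpha)=S$. At each of its points the Hessian of $\vol$ has kernel $\langle S\rangle$, so its inverse is a quadratic form $Q_\alpha$ on $S^\perp$. For all $\gamma\in S^\perp$ and $v>0$, the function
$$\alpha\mapsto Q_\alpha(\gamma)-\frac{n-2}{2nv}(\gamma\cdot\alpha)^2$$
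is concave on every convex subset of the chamber on which $\vol>v$.
\end{theorem}

We can also restrict $\vol$ to subspaces, such as $N^1(X,\R)$, and to segments, even when they lie in a wall or start on one.

\begin{theorem}\label{t4}
Let $X$ be a compact K\"ahler manifold.
\begin{itemize}
\item[(a)] For every affine subspace $\Lambda\subset H^{1,1}(X,\R)$, the function $\vol|_\Lambda$ is four times differentiable a.e.\ on $\Lambda\cap\B$.
\item[(b)] For $\alpha$ big, $\omega$ K\"ahler and $\ve>0$ small, $t\mapsto\vol(\alpha-t\omega)$ extends from $[0,\ve)$ to a $C^2$ function on $(-\ve,\ve)$ with semiconvex second derivative. There are examples where it is five times differentiable at no point of $(0,\ve)$.
\end{itemize}
\end{theorem}

\begin{rmk}
By (b), $\vol(\alpha-t\omega)$ is always $C^{2,1}$ up to $t=0$, whereas $\vol(\alpha+t\omega)$ need not have H\"older second derivative there \cite[Theorem 1.4]{CT}. On the other hand, (b) disproves Lazarsfeld's conjecture \cite[Remark 1.5]{CT} that $\vol(\alpha-t\omega)$ is smooth for small $t\geq0$. Theorem \ref{t2} is also incompatible with the generic analyticity predicted in \cite[Conjecture 2.18]{ELMNP}.
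\end{rmk}

\begin{rmk}
For volumes of polytopes, an analog of the $C^2$ assertion in Theorem \ref{t1} is \cite[Theorem 8.13]{HI}. We do not know whether the remainder $o(|\beta|^4)$ in Theorem \ref{t1}(b) is a.e.\ $O(|\beta|^{4+\delta})$ for some $\delta>0$.
\end{rmk}

Section \ref{s2} contains the proofs of Theorems \ref{t1} and \ref{t3}. The main new input is the Hodge-Riemann relation for $(2,2)$-classes, applied to Fujita approximations. Section \ref{s3} constructs the example of Theorem \ref{t2}, and Section \ref{s4} deduces Theorem \ref{t4}.

\section{Semiconvexity of the Hessian}\label{s2}
We assume $n\geq2$, the case of curves being trivial. Classes and divisors are identified with their pullbacks under modifications. Besides \eqref{diff}, which gives $\Phi(\alpha)\cdot\alpha=\vol(\alpha)$, we use the following standard facts about a big class $\alpha$.

\begin{itemize}
\item[(F1)] \cite{Bo,BDPP,BEGZ} The volume is unchanged by pulling back under a modification and adding an effective exceptional divisor. For $A$ nef, $\Phi(\alpha)\cdot A=\sup\zeta^{n-1}\cdot A$, where $\zeta=\alpha-F$ ranges over nef classes on K\"ahler modifications, with $F$ an effective $\R$-divisor. The function $\zeta\mapsto(\zeta^{n-1}\cdot A)^{\frac1{n-1}}$ is concave on the nef cone (Khovanskii-Teissier).
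\item[(F2)] \cite{Bo2} Let $\nu(\alpha,D)$ be the generic Lelong number along a prime divisor $D$ of a positive current with minimal singularities in $\alpha$. It is convex, hence continuous, in $\alpha\in\B$. If $F\geq0$ and $\alpha-F$ is nef, then $\nu(\alpha,D)\leq\ord_DF$. If $0\leq N\leq\sum\nu(\alpha,D)D$, then $\vol(\alpha-N)=\vol(\alpha)$ and $\nu(\alpha-N,D)=\nu(\alpha,D)-\ord_DN$.
\item[(F3)] \cite{Bo2} $E_{nK}(\alpha)$ is the set of points where all K\"ahler currents in $\alpha$ have positive Lelong number. Some K\"ahler current in $\alpha$ has analytic singularities exactly along $E_{nK}(\alpha)$.
\end{itemize}

By (F3), $\mathcal{C}_D$ is convex and $E_{nK}(\alpha')\subset E_{nK}(\alpha)$ for $\alpha'$ near $\alpha$. This gives the openness and local finiteness stated in the Introduction. Moreover, if $\nu(\alpha,D)=0$ then $\alpha+\omega\in\mathcal{C}_D$ for every K\"ahler class $\omega$. So the closure of $\mathcal{C}_D$ in $\B$ is $\{\nu(\cdot,D)=0\}$, and
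\begin{equation}\label{wall}
\alpha\notin\W\iff\nu(\alpha,D)>0\text{ for all }D\in S(\alpha).
\end{equation}

\subsection{The inverse Lefschetz form}
Let $\zeta$ be a K\"ahler class on a compact manifold $Y^n$ and let $\gamma\in H^{n-1,n-1}(Y,\R)$. By hard Lefschetz, $\gamma=\zeta^{n-2}\eta$ for a unique $\eta\in H^{1,1}(Y,\R)$. We define a quadratic form by
$$b_\zeta(\gamma)=\gamma\cdot\eta=\zeta^{n-2}\eta^2.$$
Computations related to the next lemma occur in work on the curvature of the K\"ahler cone, cf.\ \cite{Ma}.

\begin{lemma}\label{hr}
For fixed $\gamma$, the function $\zeta\mapsto b_\zeta(\gamma)$ satisfies:
\begin{itemize}
\item[(a)] $b_\zeta(\gamma)\leq(\gamma\cdot\zeta)^2/\zeta^n$;
\item[(b)] $\de_E\,b_\zeta(\gamma)\geq0$ for every prime divisor $E$ with $\gamma\cdot E=0$;
\item[(c)] $\de_\xi^2\,b_\zeta(\gamma)\leq(n-1)(n-2)(\gamma\cdot\xi)^2/\zeta^n$ for every $\xi\in H^{1,1}(Y,\R)$;
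\item[(d)] if $\zeta'$ is K\"ahler on a modification $Y'\to Y$, then $b_{(1-s)\zeta+s\zeta'}(\gamma)$, computed on $Y'$, tends to $b_\zeta(\gamma)$ as $s\downarrow0$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is the Hodge index theorem. Put $k=n-2$. The other statements are trivial if $k=0$, so let $k\geq1$. Differentiating $\zeta^k\eta=\gamma$ in the direction $\xi$ gives
\begin{equation}\label{dot}
\zeta^k\dot\eta=-k\zeta^{k-1}\xi\eta,
\end{equation}
and hence
$$\dot b=-k\zeta^{k-1}\xi\eta^2,\qquad \ddot b=2\zeta^k\dot\eta^2-k(k-1)\zeta^{k-2}\xi^2\eta^2,$$
the last term being absent if $k=1$.

In (b) we have $\zeta^{n-2}\eta E=0$ and $\zeta^{n-1}E>0$. The Hodge index theorem on a resolution of $E$ gives $\zeta^{n-3}\eta^2E\leq0$, as required.

If $k\geq2$, then \eqref{dot} says that the real $(2,2)$-class $\Gamma=k\xi\eta+\zeta\dot\eta$ is primitive. By the Hodge-Riemann relations,
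$$0\leq\zeta^{k-2}\Gamma^2=k^2\zeta^{k-2}\xi^2\eta^2-\zeta^k\dot\eta^2.$$
Thus $\ddot b\leq\frac{k+1}{k}\zeta^k\dot\eta^2$, and this also holds for $k=1$. By the Hodge index theorem and \eqref{dot}, $\zeta^k\dot\eta^2\leq(\zeta^{k+1}\dot\eta)^2/\zeta^n=k^2(\gamma\cdot\xi)^2/\zeta^n$. This proves (c).

For (d), choose K\"ahler forms $\omega\in\zeta$ and $\omega'\in\zeta'$. Let $\|\cdot\|$ and $\|\cdot\|_s$ be the $L^2$ norms of harmonic representatives for $\omega$ and for $\omega_s=(1-s)\omega+s\omega'$. Splitting $\eta$ into a multiple of $\zeta$ and a primitive class gives
$$b_\zeta(\gamma)=n\frac{(\gamma\cdot\zeta)^2}{\zeta^n}-\frac{\|\gamma\|^2}{(n-2)!},$$
so we must show that $\|\gamma\|_s\to\|\gamma\|$. The pointwise $\omega_s$-norm of a smooth form pulled back from $Y$ is bounded uniformly for $s\leq\frac12$, and converges a.e.\ to its $\omega$-norm. By dominated convergence, $\limsup\|a\|_s\leq\|a\|$ for every class $a$ on $Y$. Apply this to $\gamma$ and to its Hodge dual $*\gamma$. Since $\|\gamma\|^2=\gamma\cdot{*\gamma}\leq\|\gamma\|_s\|{*\gamma}\|_s$, the claim follows.
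\end{proof}

\subsection{Fujita approximations}
Fix $\alpha_0\in\B\setminus\W$, and put $Z=E_{nK}(\alpha_0)$ and $S=S(\alpha_0)$. If $Z=\emptyset$, then $\vol(\alpha)=\alpha^n$ near $\alpha_0$, and Theorems \ref{t1} and \ref{t3} hold there by Lemma \ref{hr}(c). So assume $Z\neq\emptyset$.

Resolving the current in (F3), we get a composition $X_1\to X$ of blowups with smooth centers over $Z$, and an effective $\R$-divisor $G$ whose support is the preimage of $Z$, such that $\alpha_0-G$ is K\"ahler on $X_1$. Fix a Euclidean norm on $H^{1,1}(X,\R)$ and a K\"ahler class $\kappa$ on $X_1$ such that
$$\kappa-2G\ \text{ and }\ \kappa-\beta\ \text{ are nef, for all }\beta\in H^{1,1}(X,\R)\text{ with }|\beta|\leq1.$$
Choose $r,c>0$ small, so that the ball $B_{2r}(\alpha_0)$ lies in one chamber and
$$\alpha-G-c\kappa\ \text{ and }\ \alpha-(1-2c)G\ \text{ are K\"ahler on }X_1,\text{ for all }\alpha\in B_{2r}(\alpha_0).$$
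Put $\Omega=B_r(\alpha_0)$. Constants $C$ may depend on these data and on fixed test classes, but never on the approximations chosen below.

A \emph{model} is a composition $Y\to X_1$ of blowups with smooth centers over $Z$. Any two models are dominated by a third. A \emph{boundary divisor} is an $\R$-divisor on a model supported over $Z$, that is, on the support of $G$. Classes in $S^\perp$ vanish on all boundary divisors.

For $\alpha\in\Omega$ we have $\Phi(\alpha)\in S^\perp$, by \eqref{diff}, \eqref{wall} and (F2). Also, \eqref{diff} and (F1) show that the positive product of $\alpha$ on $X_1$ is the pullback of $\Phi(\alpha)$. So the formula for $\Phi(\alpha)\cdot A$ in (F1) holds for nef classes $A$ on $X_1$.

Let $\K(\alpha)$ be the set of decompositions $\zeta=\alpha-F$, with $F$ an effective boundary divisor on some model and $\zeta$ K\"ahler on that model. We call $\zeta$ \emph{$\ve$-optimal} if
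$$F\leq F'+\ve G$$
for every effective $\R$-divisor $F'$ on a K\"ahler modification with $\alpha-F'$ nef.

\begin{lemma}\label{approx}
Let $\alpha\in\Omega$ and $0<\ve\leq c$. There is an $\ve$-optimal element of $\K(\alpha)$, on a model that dominates any given one. Every $\ve$-optimal $\zeta=\alpha-F$ satisfies:
\begin{itemize}
\item[(a)] $F\leq(1-c)G$;
\item[(b)] $0\leq\Phi(\alpha)\cdot A-\zeta^{n-1}\cdot A\leq C\ve$ for $A$ in a bounded set of nef classes on $X_1$; moreover $\zeta^{n-1}\cdot G\leq C\ve$ and $\zeta^n\geq\vol(\alpha)-C\ve$;
\item[(c)] if $\alpha'\in\Omega$, $F'\geq0$ and $\alpha'-F'$ is nef, then $F\leq F'+(\ve+|\alpha-\alpha'|/r)G$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $s=\ve/2$. A current with minimal singularities in $\alpha$ has locally bounded potentials off $Z$. Demailly's regularization \cite{De} gives a less singular current in $\alpha$ with analytic singularities and arbitrarily small negative part. Resolving it on a model $Y$, which we may take as high as we like, we get a boundary divisor $N\geq0$ with $\alpha-N+cs\kappa$ nef. For every prime divisor $E$ over $X$ we have $\ord_EN\leq\nu(\alpha,E)$. By (F2), $N\leq F'$ whenever $F'\geq0$ and $\alpha-F'$ is nef.

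Adding a small exceptional divisor to $G$, we find $G\leq G'\leq2G$ with $\alpha-G'-c\kappa$ K\"ahler on $Y$. Then $\alpha-(1-s)N-sG'$ is K\"ahler on $Y$ and $\ve$-optimal.

For (a), take $F'=(1-2c)G$. For (b), let $\zeta'=\alpha-F'$ be as in (F1). Then $\zeta+\ve\kappa-\zeta'$ and $C\kappa-\zeta$ are pseudoeffective, so
$$\zeta'^{\,n-1}\cdot A\leq(\zeta+\ve\kappa)^{n-1}\cdot A\leq\zeta^{n-1}\cdot A+C\ve.$$
This gives the first claim. The second follows by taking $A=\kappa$ and $A=\kappa-G$, and the third from $\zeta^n\geq\zeta^{n-1}\cdot(\alpha-G)$.

For (c), write $\alpha=(1-t)\alpha'+t\alpha''$ with $\alpha''\in B_{2r}(\alpha_0)$ and $t=|\alpha-\alpha'|/(r+|\alpha-\alpha'|)$, and note that $\alpha-(1-t)F'-tG$ is nef.
\end{proof}

For $\alpha\in\Omega$ and $\gamma\in S^\perp$ we define
$$\hat b_\alpha(\gamma)=\sup_{\zeta\in\K(\alpha)}b_\zeta(\gamma).$$

\begin{proposition}\label{conv}
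If $\zeta_\ve\in\K(\alpha)$ is $\ve$-optimal, then $b_{\zeta_\ve}(\gamma)\to\hat b_\alpha(\gamma)<\infty$ as $\ve\to0$. In particular $\hat b_\alpha$ is a quadratic form on $S^\perp$. For $v>0$, the function
$$\alpha\mapsto\hat b_\alpha(\gamma)-\frac{(n-1)(n-2)}{2v}(\gamma\cdot\alpha)^2$$
is concave on $\Omega\cap\{\vol>v\}$. Hence $\hat b_\alpha$ is locally Lipschitz in $\alpha$.
\end{proposition}
\begin{proof}
Every model carries an element of $\K(\alpha)$. By Lemma \ref{hr}(d), taking a convex combination with it moves any $\zeta\in\K(\alpha)$ to a given higher model, changing $b_\zeta(\gamma)$ and $\zeta^n$ arbitrarily little.

Suppose that $\alpha-F,\alpha-F'\in\K(\alpha)$ and $F'\leq F$. Move both to a common model, using the same auxiliary element and the same weight, so that the inequality is preserved. Lemma \ref{hr}(b), applied along the segment joining them, gives in the limit $b_{\alpha-F'}(\gamma)\geq b_{\alpha-F}(\gamma)$.

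Now fix $\zeta\in\K(\alpha)$. For small $\ve$ we have $\zeta-\ve G\in\K(\alpha)$, and so
$$b_{\zeta-\ve G}(\gamma)\leq b_{\zeta_\ve}(\gamma)\leq\frac{(\gamma\cdot\alpha)^2}{\vol(\alpha)-C\ve}.$$
The left side tends to $b_\zeta(\gamma)$, which proves the first assertion.

Let $\alpha,\alpha'\in\Omega$ have volume $>v$. Choose $\zeta\in\K(\alpha)$ and $\zeta'\in\K(\alpha')$ on one model, with $\zeta^n,\zeta'^{\,n}>v$, which nearly attain the two suprema. For $t\in[0,1]$ put $\alpha_t=(1-t)\alpha+t\alpha'$ and $\zeta_t=(1-t)\zeta+t\zeta'\in\K(\alpha_t)$. Then $\zeta_t^n>v$ and $\gamma\cdot\zeta_t=\gamma\cdot\alpha_t$. By Lemma \ref{hr}(c), $b_{\zeta_t}(\gamma)-\frac{(n-1)(n-2)}{2v}(\gamma\cdot\alpha_t)^2$ is concave in $t$. Since $\hat b_{\alpha_t}(\gamma)\geq b_{\zeta_t}(\gamma)$, we are done.
\end{proof}

\subsection{Identification with the inverse Hessian}
The difficulty in the next result is that the number of boundary components is unbounded along the approximations. We must show that their total contribution is negligible.

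\begin{proposition}\label{key}
Suppose that $\Phi$ is differentiable at $\alpha\in\Omega$. Then for all $\beta\in H^{1,1}(X,\R)$ and $\gamma\in S^\perp$, the bilinear form of $\hat b_\alpha$ satisfies
$$\hat b_\alpha\big(d\Phi_\alpha(\beta),\gamma\big)=(n-1)\,\gamma\cdot\beta.$$
\end{proposition}
\begin{proof}
Assume $|\beta|\leq1$ and let $h>0$ be small. On any model we write $G=\sum_iG_i$, where the $G_i$ are positive multiples of distinct prime divisors.

First choose an $h^2$-optimal $\zeta_-=\alpha-h\beta-F_-$ on a model $Y_-$. Let $\sigma\in(0,1]$ be a lower bound for the positive numbers $\zeta_-^{n-1}G_i$ on $Y_-$. Then choose a $\sigma h^2$-optimal $\zeta_+=\alpha+h\beta-F_+$ on a model $Y$ dominating $Y_-$. From now on we work on $Y$, and put
$$\zeta=\tfrac12(\zeta_++\zeta_-)=\alpha-F,\qquad\xi=\tfrac12(\zeta_+-\zeta_-),\qquad A=\alpha-G.$$
Let $\delta=(1+1/r)h$. By Lemma \ref{approx}, $\zeta\in\K(\alpha)$ is $\delta$-optimal, and
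\begin{equation}\label{close}
-\delta G\leq F_+-F_-\leq\delta G,\qquad cG\leq G-F\leq G.
\end{equation}

\smallskip\noindent\emph{Step 1: a mass bound.} We claim that
\begin{equation}\label{mass}
\zeta^{n-1}G\leq Ch^2.
\end{equation}
By \eqref{diff} and since $\Phi$ takes values in $S^\perp$,
\[\begin{split}
\Phi(\alpha\pm h\beta)\cdot A&=\vol(\alpha\pm h\beta)\mp h\,\Phi(\alpha\pm h\beta)\cdot\beta\\
&=\vol(\alpha)\pm(n-1)h\,\Phi(\alpha)\cdot\beta+O(h^2).
\end{split}\]
The Khovanskii-Teissier inequality and Lemma \ref{approx}(b) then give
$$\zeta^{n-1}A\geq(\zeta_+^{n-1}A)^{\frac12}(\zeta_-^{n-1}A)^{\frac12}\geq\vol(\alpha)-Ch^2.$$
As $\zeta^n\leq\vol(\alpha)$, we get $c\,\zeta^{n-1}G\leq\zeta^{n-1}(G-F)=\zeta^n-\zeta^{n-1}A\leq Ch^2$.

\smallskip\noindent\emph{Step 2: a Hardy inequality.} For a boundary divisor $e=\sum u_iG_i$ and an $(n-1,n-1)$-class $\Gamma$, put $m(\Gamma;e)=\sum u_i^2\,\Gamma\cdot G_i$. Let $T$ be a product of $n-2$ nef classes, so that $TG_iG_j\geq0$ for $i\neq j$. If $H=\sum w_iG_i$ with all $w_i>0$, then, as in the usual proof of Zariski's lemma,
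\begin{equation}\label{zar}
-Te^2=\sum_{i<j}w_iw_j\Big(\frac{u_i}{w_i}-\frac{u_j}{w_j}\Big)^2TG_iG_j-\sum_i\frac{u_i^2}{w_i}\,THG_i.
\end{equation}
Define $\E_T(e)=-Te^2+m(T\kappa;e)$. Taking $H=G$ gives
$$\E_T(e)=\sum_{i<j}(u_i-u_j)^2\,TG_iG_j+m(T(\kappa-G);e)\geq\tfrac12m(T\kappa;e)\geq0.$$
In particular, $\E_T$ does not increase when each $u_i$ is replaced by $\min(|u_i|,M)$, for $M\geq0$. Write $\E=\E_{\zeta^{n-2}}$. We claim that for all $e$,
\begin{equation}\label{hardy}
m(\zeta^{n-1};e)\leq Ch\,\E(e),\qquad\E(e)\leq-C\zeta^{n-2}e^2.
\end{equation}

Apply \eqref{zar} with $H=2\delta G\pm(F_+-F_-)$. Here $\delta\leq w_i\leq3\delta$ by \eqref{close}, and the class of $-H$ is $\zeta_\pm-\zeta_\mp\mp2h\beta-2\delta G$. Dropping the first sum, we get
$$\E_T(e)\geq\frac1{3\delta}m(T\zeta_\pm;e)-\frac1\delta m(T\zeta_\mp;e)-Cm(T\kappa;e),$$
and so $m(T\zeta_\pm;e)\leq3m(T\zeta_\mp;e)+Ch\,\E_T(e)$. If $T$ is a monomial in $\zeta_+,\zeta_-$, then $\E_T\leq2^{n-2}\E$ by linearity in $T$. Therefore the quantities $m_j(e)=m(\zeta_+^j\zeta_-^{n-1-j};e)$ satisfy
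\begin{equation}\label{swap}
m_j(e)\leq Cm_k(e)+Ch\,\E(e),\qquad0\leq j,k\leq n-1.
\end{equation}

The weight $\zeta_-^{n-1}G_i$ is zero if $G_i$ is exceptional over $Y_-$, and at least $\sigma$ otherwise. Let $M$ be the maximum of $|u_i|$ over the latter indices, and put $e'=\sum\min(|u_i|,M)G_i$. Then $m_0(e')=m_0(e)\geq\sigma M^2$, while Lemma \ref{approx}(b) gives
$$m_{n-1}(e')\leq M^2\,\zeta_+^{n-1}G\leq CM^2\sigma h^2\leq Ch^2m_0(e).$$
Applying \eqref{swap} to $e'$ yields $m_0(e)\leq Ch^2m_0(e)+Ch\,\E(e)$. So $m_0(e)\leq Ch\,\E(e)$ for $h$ small. By \eqref{swap} the same holds for every $m_j(e)$, which proves the first inequality in \eqref{hardy}.

Next apply \eqref{zar} with $T=\zeta^{n-2}$ and $H=G-F$, whose class is $\zeta-A$. Since $c\leq w_i\leq1$ and $A-c\kappa$ is nef,
$$-\zeta^{n-2}e^2\geq c\,m(\zeta^{n-2}\kappa;e)-c^{-1}m(\zeta^{n-1};e).$$
Hence $\E(e)\leq-(1+c^{-1})\zeta^{n-2}e^2+Ch\,\E(e)$, and the second inequality follows for $h$ small.

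\smallskip\noindent\emph{Step 3: the derivative of $\Phi$.} We claim that for each $\omega\in H^{1,1}(X,\R)$,
\begin{equation}\label{der}
(n-1)\,\zeta^{n-2}\xi\omega=h\,d\Phi_\alpha(\beta)\cdot\omega+o(h).
\end{equation}
By linearity we may take $\omega$ K\"ahler, and the estimate is then uniform on bounded sets of classes. Put
$$\phi(t)=\big((\zeta+t\xi)^{n-1}\omega\big)^{\frac1{n-1}},\qquad\psi(t)=\big(\Phi(\alpha+t\beta)\cdot\omega\big)^{\frac1{n-1}}.$$
The function $\phi$ is concave on $[-1,1]$. By Lemma \ref{approx}(b), we have $\phi(\pm1)=\psi(\pm h)+O(h^2)$ and $\psi(0)-Ch\leq\phi(0)\leq\psi(0)$. Thus
$$\psi(h)-\psi(0)-Ch^2\leq\phi'(0)\leq\psi(0)-\psi(-h)+Ch^2.$$
So $\phi'(0)=h\psi'(0)+o(h)$, which gives \eqref{der}.

\smallskip\noindent\emph{Step 4: conclusion.} Fix a complement $V$ of $\langle S\rangle$ in $H^{1,1}(X,\R)$. Solve $\zeta^{n-2}\eta=\gamma$ on $Y$, and write $\eta=\bar\eta+e$, with $\bar\eta\in V$ and $e=\sum u_iG_i$ a boundary divisor. For $\gamma'\in S^\perp$, Proposition \ref{conv} gives
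\begin{equation}\label{lim}
\gamma'\cdot\bar\eta=b_\zeta(\gamma',\gamma)\to\hat b_\alpha(\gamma',\gamma)\quad\text{as }h\to0.
\end{equation}
In particular $\bar\eta$ stays bounded. Since $\zeta^{n-2}\eta e=\gamma\cdot e=0$, \eqref{hardy} and Cauchy-Schwarz give
$$\E(e)\leq C\zeta^{n-2}\bar\eta e\leq C\sum|u_i|\,\zeta^{n-2}\kappa G_i\leq Cm(\zeta^{n-2}\kappa;e)^{\frac12}\leq C\E(e)^{\frac12}.$$
Hence $\E(e)\leq C$. As $\zeta\pm\xi$ are nef, \eqref{mass} and \eqref{hardy} now imply
$$|\zeta^{n-2}\xi e|\leq\sum|u_i|\,\zeta^{n-1}G_i\leq(\zeta^{n-1}G)^{\frac12}\,m(\zeta^{n-1};e)^{\frac12}\leq Ch^{\frac32}.$$
Finally, $h\,\gamma\cdot\beta=\gamma\cdot\xi=\zeta^{n-2}\xi\bar\eta+\zeta^{n-2}\xi e$. By \eqref{der},
$$(n-1)\,\gamma\cdot\beta=d\Phi_\alpha(\beta)\cdot\bar\eta+o(1),$$
and we conclude using \eqref{lim} with $\gamma'=d\Phi_\alpha(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t3}]
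The statements are local, so we work on $\Omega$. View $\hat b_\alpha$ as a linear map $S^\perp\to H^{1,1}(X,\R)/\langle S\rangle$, and let $p$ be the projection onto this quotient. The map $\Phi$ is locally Lipschitz by \eqref{diff}. By Rademacher's theorem and Proposition \ref{key},
$$\hat b_\alpha\circ d\Phi_\alpha=(n-1)p\quad\text{for a.e. }\alpha.$$
At these points $\hat b_\alpha$ is invertible, with locally uniformly bounded inverse. By continuity it is invertible everywhere. So $d\Phi$ agrees a.e.\ with the continuous map $(n-1)\hat b_\alpha^{-1}p$, and therefore $\Phi$ is $C^1$. Thus $\vol$ is $C^2$, its Hessian has kernel $\langle S\rangle$, and $Q_\alpha=\hat b_\alpha/(n(n-1))$. Theorem \ref{t3} now follows from Proposition \ref{conv}.

In a basis, $Q_\alpha$ is a locally Lipschitz symmetric matrix, and locally
$$Q_{\alpha+\beta}+Q_{\alpha-\beta}-2Q_\alpha\leq C|\beta|^2\,\mathrm{Id}.$$
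Its inverse $M_\alpha$, the Hessian, satisfies
$$M_{\alpha\pm\beta}=M_\alpha-M_\alpha(Q_{\alpha\pm\beta}-Q_\alpha)M_\alpha+O(|\beta|^2).$$
Hence $M_{\alpha+\beta}+M_{\alpha-\beta}-2M_\alpha\geq-C|\beta|^2\,\mathrm{Id}$, so each $\de_\xi^2\vol$ is locally semiconvex.

By polarization, every second derivative of $\vol$ is locally a difference of convex functions, which gives (a). By Alexandrov's theorem the Hessian has a second order expansion at a.e.\ point, and integrating it twice gives (b).
\end{proof}

\section{Failure of fifth order differentiability}\label{s3}
We now prove Theorem \ref{t2}. As in \cite[\S3]{CT}, we use a $\mathbb{P}^1$-bundle to integrate the volume of a $3$-fold up to the boundary of its big cone. As in \cite{FLT}, that volume is controlled by a group acting on a hyperbolic space. Our $3$-fold is birational to one of Schoen's fiber products \cite{Sc}.

A \emph{Farey interval} is an interval $I=[\frac pq,\frac{p'}{q'}]\subset[0,1]$ with $p'q-pq'=1$, so that $|I|=1/(qq')$. These intervals form a binary tree, obtained from $[0,1]$ by repeatedly cutting at $\frac{p+p'}{q+q'}$. Summing over all of them, we define a function of Takagi type:
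$$\Psi(x)=\sum_I|I|^{-3}\rho_I(x)_+^4,\qquad\rho_I(x)=\Big(x-\frac pq\Big)\Big(\frac{p'}{q'}-x\Big).$$

\begin{lemma}\label{farey}
The function $\Psi$ is not five times differentiable at any point of $(0,1)$, and is not $C^{3,1}$ on any open subinterval.
\end{lemma}
\begin{proof}
Call a Farey interval $J=[\frac pq,\frac{p'}{q'}]$ \emph{balanced} if $\theta=q/q'\in[\frac12,2]$, and put
$$\Psi_J(t)=|J|^{-5}\sum_{I\subset J}|I|^{-3}\rho_I\big(\tfrac pq+t|J|\big)_+^4,\qquad t\in[0,1].$$
This differs from $|J|^{-5}\Psi(\frac pq+t|J|)$ by a polynomial of degree at most $8$. We claim that there are absolute constants $C,t_0>0$ such that, for $J$ balanced,
\begin{equation}\label{log}
C^{-1}t^4\log(1/t)\leq\Psi_J(t)\leq Ct^4\log(1/t),\qquad0<t<t_0.
\end{equation}
The intervals $I\subset J$ with left endpoint $p/q$ have relative lengths $|I|/|J|$ equal to $\ell_k=1/(1+k\theta)$, $k\geq0$. They contribute $t^4\sum_k\ell_k(1-t/\ell_k)_+^4$, which is comparable to $t^4\log(1/t)$.

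Any other interval that contributes has relative length at most $\ell_k-\ell_{k+1}\leq6t^2$, where $\ell_{k+1}<t<\ell_k$. There is at most one such interval in the $j$-th generation below $J$, and its relative length is also at most $2/(j+2)$. Each contributes at most the fifth power of its relative length. Their total is thus at most $(6t^2)^3\sum_j4(j+2)^{-2}=O(t^6)$, which proves \eqref{log}.

No function of the form $\text{polynomial}+O(t^4)$ satisfies \eqref{log}. Note also that a left step followed by a right step in the tree, or vice versa, always ends at a balanced interval. Consequently every rational point of $(0,1)$ is the left endpoint of a balanced interval. So $\Psi$ is neither four times differentiable at such a point nor $C^{3,1}$ near it.

For the same reason, an irrational $x$ lies in balanced intervals $J_k$ with $|J_k|\to0$. If $\Psi$ were five times differentiable at $x$, there would be polynomials $P_k$ of degree at most $8$ with $\sup_{[0,1]}|\Psi_{J_k}-P_k|\to0$. By \eqref{log} they are bounded on $[0,t_0]$. A subsequence would then converge to a polynomial satisfying \eqref{log}, which is impossible.
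\end{proof}

Let $\Sigma\to\mathbb{P}^1$ be the rational elliptic surface of the Hesse pencil. It has four singular fibers, all of type $I_3$, nonconstant $j$-invariant and finite Mordell-Weil group (see \cite{Be,Sc}). Let $\ov\Sigma\to\mathbb{P}^1$ be its Weierstrass model, whose fibers are irreducible plane cubics. Denote by $O$ the zero section and by $f$ the fiber class. Then $O^2=-1$, and $O+f$ is nef with $(O+f)^2=1$.

The smooth points of the fibers form a group scheme $\Sigma^\circ$. Put
$$U=\{(P_1,P_2,P_3):P_1+P_2+P_3=0\}\cong\Sigma^\circ\times_{\mathbb{P}^1}\Sigma^\circ,$$
and let $W$ be the normalization of the closure of $U$ in the triple fiber product of $\ov\Sigma$. Every triple in this closure is cut out by a line. Those outside $U$ come from lines through the node of a singular fiber, so $W\setminus U$ has codimension at least $2$.

Let $B\to W$ be a projective resolution which is an isomorphism over $U$, with exceptional prime divisors $E_j$. Let $\Theta_i=T_i+f$ be the pullback of $O+f$ by the $i$-th projection, where $T_i=\{P_i=0\}$. To a real binary quadratic form
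$$L=a_1y^2+a_2z^2+a_3(y+z)^2$$
we attach the class $\Theta(L)=\sum a_i\Theta_i$. Positive definite forms can be written uniquely as
$$L_{\tau,x,u}=\tau\big((y+xz)^2+uz^2\big),\qquad\tau,u>0,\ x\in\R.$$

\begin{proposition}\label{three}
The classes $\Theta_i,f,E_j$ span $H^{1,1}(B,\R)$. There is a polynomial $P$ such that, for $c,r_j\geq0$, $\tau,u>0$ and $0<x<1$,
$$\vol_B\Big(\Theta(L_{\tau,x,u})+cf+\sum r_jE_j\Big)=P(c,\tau,x,u)+12\tau^3\sum_I|I|^{-3}(\rho_I(x)-u)_+^3.$$
This volume is positive if $c>0$. If $L$ is not positive definite, then the class $\Theta(L)+cf+\sum r_jE_j$ is not big.
\end{proposition}
\begin{proof}
The $3$-fold $B$ is birational to $\Sigma\times_{\mathbb{P}^1}\Sigma$, which has only nodes and is an anticanonical divisor in the rational $4$-fold $\Sigma\times\Sigma$. The restriction sequence gives $H^2(B,\mathcal{O}_B)=0$, so $H^{1,1}(B,\R)$ is spanned by divisors. The generic fiber of $B\to\mathbb{P}^1$ is the square of an elliptic curve with finitely many rational points and no complex multiplication. Its Picard group is therefore spanned over $\mathbb{Q}$ by the $T_i$. Since the fibers of $U$ are irreducible, the first claim follows. The last claim holds because a big class restricts to a big, hence ample, class on a general fiber, which is an abelian surface.

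The $\Theta_i$ and $f$ are pulled back from $W$. So the $r_j\geq 0$ do not affect the volume, and sections can be counted on $U$. The permutations of the $P_i$ and the involution $\iota(P_1,P_2)=(P_1,-P_2)$ generate an action of $GL_2(\mathbb{Z})$ on $U$. The Weierstrass coordinate $\wp$ is a rational section of $\mathcal{O}(2f)$, and $\wp(P_1)-\wp(P_2)$ has divisor $T_3+\iota^*T_3-2T_1-2T_2$ on $U$. Hence
$$\iota^*\Theta_3\sim2\Theta_1+2\Theta_2-\Theta_3,$$
which matches $(y-z)^2=2y^2+2z^2-(y+z)^2$. It follows that $\vol_B(\Theta(L)+cf)$ is invariant under the action of $GL_2(\mathbb{Z})$ on $L$.

For $i\neq j$ we have $\Theta_i^3=f\Theta_i^2=0$ and $\Theta_i^2\Theta_j=f\Theta_i\Theta_j=1$. The divisors $T_1$ and $T_2$ meet transversally along the zero section, so $T_1T_2T_3=O^2=-1$ and $\Theta_1\Theta_2\Theta_3=2$. Let $\sigma_k$ be the elementary symmetric functions of the $a_i$, so that $\sigma_2=\det L$. On the cone $\{a_1,a_2,a_3\geq0\}$ the class $\Theta(L)+cf$ is nef, and its volume is the polynomial
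$$P=6c\sigma_2+3(\sigma_1\sigma_2+\sigma_3).$$
The involution $\iota$ acts by $(a_1,a_2,a_3)\mapsto(a_1+2a_3,a_2+2a_3,-a_3)$, and this substitution changes $P$ into $P-12a_3^3$. So on the adjacent cone across $\{a_3=0\}$ the volume is $P+12|a_3|^3$. Here $a_3$ is the value of the bilinear form of $L$ on the standard basis.

In the coordinate $x+i\sqrt u$, the $GL_2(\mathbb{Z})$-translates of $\{a_1,a_2,a_3\geq0\}$ are the triangles of the Farey tessellation of the upper half plane, and the original cone is the triangle $(0,1,\infty)$. In particular the volume is at least $6c\det L$. The edge joining the endpoints of $I=[\frac pq,\frac{p'}{q'}]$ is the zero set of
$$L_{\tau,x,u}\big((-p,q),(-p',q')\big)=\tau|I|^{-1}(u-\rho_I(x)).$$
By invariance, crossing this edge downwards adds $12\tau^3|I|^{-3}(\rho_I(x)-u)^3$ to the polynomial that gives the volume. Summing over the edges above $x+i\sqrt u$ proves the formula.
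\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $X=\mathbb{P}_B(\mathcal{O}_B\oplus\mathcal{O}_B(-\Theta_2))$, with tautological class $H$. For a divisor $D$ on $B$ and an integer $\lambda>0$,
$$h^0(X,m(\lambda H+D))=\sum_{k=0}^{m\lambda}h^0(B,mD-k\Theta_2).$$
The summands decrease with $k$, since $\Theta_2$ is effective. Comparing with Riemann sums, we obtain (cf.\ Wolfe \cite{Wo})
$$\vol_X(\lambda H+D)=4\int_0^\lambda\vol_B(D-s\Theta_2)\,ds.$$
This extends to real $D$ and $\lambda>0$ by homogeneity and continuity.

Let $\mathcal{U}$ be the set of classes $\lambda H+\Theta(L_{\tau,x,u})+cf+\sum r_jE_j$ with
$$c,r_j,\tau>0,\qquad0<x<1,\qquad u>\tfrac14,\qquad\lambda>\tau u.$$
By Proposition \ref{three} it is an open cone of big classes in $H^{1,1}(X,\R)=N^1(X,\R)$. Subtracting $s\Theta_2$ replaces $u$ by $u-s/\tau$, and $\rho_I\leq\frac14$. So on $\mathcal{U}$ we have
\begin{equation}\label{formula}
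\vol_X=4\tau\int_0^uP(c,\tau,x,s)\,ds+12\,\tau^4\,\Psi(x).
\end{equation}
The first term is a polynomial. Varying $x$ alone and applying Lemma \ref{farey} completes the proof.
\end{proof}

\section{Volume along subspaces and segments}\label{s4}
Any big class can be moved off the walls without changing its volume:

\begin{lemma}\label{shift}
Let $\alpha\in\B$ and $\Delta=\sum_{D\in S(\alpha)}D$. Then $\vol(\alpha+\Delta)=\vol(\alpha)$ and $\alpha+\Delta\notin\W$.
\end{lemma}
\begin{proof}
Let $\alpha'=\alpha-t\omega$, with $\omega$ K\"ahler and $t>0$ small. For $D\in S(\alpha)$ we have $\nu(\alpha',D)>0$, since otherwise $\alpha\in\mathcal{C}_D$. By (F2), for small $s\leq0$,
$$\vol(\alpha'+s\Delta)=\vol(\alpha'),\qquad\nu(\alpha'+s\Delta,D)=\nu(\alpha',D)+s.$$
Concavity of $\vol^{1/n}$ and convexity of $\nu$ give $\vol(\alpha'+\Delta)\leq\vol(\alpha')$ and $\nu(\alpha'+\Delta,D)\geq1$. Letting $t\to0$, the same holds for $\alpha$. The reverse inequality of volumes is clear. Since $S(\alpha+\Delta)\subset S(\alpha)$, we conclude by \eqref{wall}.
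\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Fix $\alpha\in\B$, with $\Delta$ as above. By Lemma \ref{shift}, $\vol(\alpha')=\vol(\alpha'+\Delta)$ whenever $S(\alpha')=S(\alpha)$. Theorem \ref{t1} applies to the right hand side for all $\alpha'$ near $\alpha$, and semiconvexity is preserved by restriction to affine subspaces.

For (a), the relative boundaries of the convex sets $\mathcal{C}_D\cap\Lambda$ form a closed null subset of $\Lambda\cap\B$. Off this set, $S$ is locally constant on $\Lambda$, so the pure second derivatives of $\vol|_\Lambda$ are locally semiconvex. We conclude by Alexandrov's theorem as before.

For (b), we have $S(\alpha-t\omega)=S(\alpha)$ for small $t\geq0$, so $\vol(\alpha+\Delta-t\omega)$ is the required extension. Finally, take $X$ and $\alpha\in\mathcal{U}$ as in Section \ref{s3}. Since the ample cone is open, we can choose an ample class $\omega$ such that the parameter $x$ has nonzero derivative along $\alpha-t\omega$ at $t=0$. By \eqref{formula} and Lemma \ref{farey}, $\vol_X(\alpha-t\omega)$ is not five times differentiable at any small $t>0$.
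\end{proof}

\begin{thebibliography}{ELMNP}
\bibitem[Be]{Be} A. Beauville, \emph{Les familles stables de courbes elliptiques sur $\mathbb{P}^1$ admettant quatre fibres singuli\`eres}, C. R. Acad. Sci. Paris \textbf{294} (1982).
\bibitem[Bo1]{Bo} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).
\bibitem[Bo2]{Bo2} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).
\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).
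\bibitem[CT]{CT} J. Cao, V. Tosatti, \emph{Regularity of the volume function}, arXiv:2505.14495.
\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).
\bibitem[ELMNP]{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye, M. Popa, \emph{Asymptotic invariants of line bundles}, Pure Appl. Math. Q. \textbf{1} (2005).
\bibitem[FLT]{FLT} S. Filip, J. Lesieutre, V. Tosatti, \emph{The volume of a divisor and cusp excursions of geodesics in hyperbolic manifolds}, arXiv:2312.01012.
\bibitem[HI]{HI} Y. Hu, M. N. Ivaki, \emph{Centro-affine spectral geometry of polytopes}, arXiv:2609.21670.
\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).
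\bibitem[Ma]{Ma} G. Magn\'usson, \emph{Cohomological expression of the curvature of K\"ahler moduli}, preprint.
\bibitem[Sc]{Sc} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. \textbf{197} (1988).
\bibitem[To]{To} V. Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. \textbf{32} (2019).
\bibitem[Wo]{Wo} A. Wolfe, \emph{Asymptotic invariants of graded systems of ideals and linear systems on projective bundles}, PhD thesis, University of Michigan, 2005.
\end{thebibliography}

\end{document}
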